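# The Neukirch–Uchida theorem for finite sets of primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isomorphism between the étale fundamental groups of $\operatorname{Spec}\mathcal O_{K_1,S_1}$ and $\operatorname{Spec}\mathcal O_{K_2,S_2}$ comes from a unique isomorphism of their universal covers, provided that three suitable rational primes are invertible on both schemes. The prime $2$ and any two odd primes will do. The number fields are arbitrary, the sets $S_i$ may be finite, and no conjecture is assumed. In particular, every automorphism of $\pi_1(\operatorname{Spec}\mathbb Z[1/30])$ is inner.

## 1. Introduction

Let $K$ be a number field and $S$ a set of finite primes of $K$. Let $K_S$ be the maximal extension of $K$ unramified at the finite primes outside $S$, with no condition at infinity. Put
$$G_{K,S}=\operatorname{Gal}(K_S/K)=\pi_1(\operatorname{Spec}\mathcal O_{K,S}).$$
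When $S$ consists of all primes, Neukirch and Uchida [Ne, Uc] proved that isomorphisms between such groups come from isomorphisms of fields. The basic anabelian question for arithmetic curves is whether this persists for smaller $S$, and above all for finite $S$ (cf. [NSW, 12.3.4], [Iv1]). Its analogue for affine hyperbolic curves over finite fields is a theorem of Tamagawa [Ta].

### Previous results

For finite $S$, Ivanov [Iv1] showed that recovering the decomposition groups at $S$ is equivalent to recovering a cyclotomic character on an open subgroup. He recovered both under an unproved finiteness hypothesis on Tate–Shafarevich groups. A conditional approach to the primes outside $S$ is in [Iv3].

The known theorems that recover the field require $S$ to have positive upper density. Ivanov [Iv2] treated certain stable sets. Shimizu [Sh1] treated sets of positive upper density under further hypotheses. In [Sh2] he proved that group isomorphisms are induced by field isomorphisms. The main hypothesis there is that, for every finite Galois subextension $L$ of $K_S/K$, the rational primes that are invertible in $\mathcal O_{K,S}$ and split completely in $L$ have positive upper density. Mao and Wang [MW] gave a reconstruction algorithm in density one.

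The variants in [ST, Oz, KS], and the recent proof of Uchida's conjecture on open homomorphisms [OA], also concern extensions in which infinitely many primes ramify. To my knowledge, no Neukirch–Uchida theorem was known for finite $S$.

### New results

Let $N$ be a squarefree positive integer. Call a prime $p\mid N$ *CM-split* if $-1$ does not lie in the closed subgroup generated by $p$ in $\prod_{q\mid N,\,q\ne p}\mathbb Z_q^\times$. Equivalently, complex conjugation does not lie in the decomposition group of $p$ in $\mathbb Q(\mu_{N^\infty})/\mathbb Q$. Call $N$ *admissible* if it has at least three prime factors, at least two of which are CM-split.

An odd prime generates a torsion-free closed subgroup of $\mathbb Z_2^\times$. Hence **every even squarefree $N$ with at least three prime factors is admissible.** So is a product $p\ell r$ of distinct odd primes with $p\equiv\ell\equiv1\pmod r$.

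Throughout, $K_1,K_2\subset\overline{\mathbb Q}$ are number fields, and $S_i$ is a set of finite primes of $K_i$, finite or infinite. We put $\Omega_i=(K_i)_{S_i}$ and $G_i=G_{K_i,S_i}$, and we fix an isomorphism of profinite groups
$$\sigma:G_1\to G_2 .$$

**Theorem A.** *Suppose that an admissible $N$ is invertible in both $\mathcal O_{K_1,S_1}$ and $\mathcal O_{K_2,S_2}$. Then there is a unique field isomorphism $\gamma:\Omega_1\to\Omega_2$ such that $\sigma(g)=\gamma g\gamma^{-1}$ for all $g\in G_1$. It satisfies $\gamma K_1=K_2$ and $\gamma S_1=S_2$.*

The following is immediate.

**Corollary.** *Under this hypothesis the natural map*
$$\operatorname{Isom}(\operatorname{Spec}\mathcal O_{K_1,S_1},\operatorname{Spec}\mathcal O_{K_2,S_2})\longrightarrow\operatorname{Isom}(G_1,G_2)/\operatorname{Inn}(G_2)$$
*is bijective. In particular, for every admissible $N$:*

1. *Two number fields are isomorphic if and only if their groups $\pi_1(\operatorname{Spec}\mathcal O_K[1/N])$ are isomorphic.*
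2. *$\operatorname{Out}\pi_1(\operatorname{Spec}\mathcal O_K[1/N])=\operatorname{Aut}(K)$.*
3. *Every isomorphism between open subgroups of $\pi_1(\operatorname{Spec}\mathbb Z[1/N])$ is conjugation by a unique element of that group.*

The first step removes the unproved hypothesis from the local correspondence of [Iv1]. Let $X_i$ be the set of places of $\Omega_i$ above $S_i$, and let $D_v$ denote the decomposition group of $v$.

**Theorem B.** *Suppose that at least two rational primes are invertible in each $\mathcal O_{K_i,S_i}$, and that some rational prime is invertible in both. Then the same rational primes are invertible in the two rings, and $\sigma$ preserves the $q$-adic cyclotomic character $\chi_q$ for each such prime $q$. There is a unique bijection $\sigma_*:X_1\to X_2$ with $\sigma(D_v)=D_{\sigma_*v}$ for all $v$.*

I do not know whether Theorem A holds under the weaker hypotheses of Theorem B.

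### Method

Theorem B is read off from the dualizing module of $G_{K,S}$ (§3). It provides isomorphisms of local Galois groups. Such isomorphisms need not come from field isomorphisms, and for finite $S$ the Chebotarev theorem is of no help.

We use transcendence instead. Suppose the local isomorphisms above $p$ are known to respect the field structure of some $k\subset\overline{\mathbb Q}_p$. Then the logarithms of the units on the two sides span the same $p$-adic vector space, which has at most half the ambient dimension. The Waldschmidt–Masser theorem just fails to force a relation between the two unit groups, but one further vector, supplied by $p$-units, is enough (§5).

Applied to $\ell$-adic Kummer extensions, this identifies $\sigma$ on a large global field (§6), and hence on a large local field above $\ell$. We start with a field obtained from CM fields (§7) and then change the prime twice. The automorphic forms of Chenevier and Clozel show that this reaches an algebraically closed local field (§8).

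The Waldschmidt–Masser theorem was used in anabelian geometry in [OA], through a spanning statement similar to Lemma 2.2 below.

### Notation

We write $G_F$ for the absolute Galois group of $F$, and $\mathbb Q^{(N)}$ for the maximal extension of $\mathbb Q$ unramified outside $N\infty$. For $F\subset\overline{\mathbb Q}$, put $E_q(F)=\mathcal O_F[1/q]^\times$, and let $F_v$ be the union of the completions at $v$ of its finite subfields. If $F/\mathbb Q$ is Galois, $F_p\subset\overline{\mathbb Q}_p$ is the field generated by $\mathbb Q_p$ and the image of $F$ under any embedding.

For $v\mid q$ we normalize $\operatorname{ord}_v(q)=1$. The $p$-adic logarithm is normalized by $\log p=0$. The notation $A^{1/p^\infty}$ means all $p$-power roots of the elements of $A$. Multiplicative groups are written additively after tensoring. Finite subextensions $L_i$ of $\Omega_i/K_i$ *correspond* if $\sigma$ matches their open subgroups.

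## 2. Tools

Besides class field theory and Galois cohomology [NSW], we use four results.

**(CC1)** [CC, Théorème A; Iv1, §2]. If $p$ and one other rational prime are invertible in $\mathcal O_{K,S}$, then $(K_S)_v$ is algebraically closed for every $v\mid p$.

**(CC2)** Let $p,s,r$ be distinct primes. Let $\tau$ be an irreducible $n$-dimensional $\overline{\mathbb Q}_r$-representation of $G_{\mathbb Q_p}$ with finite image, no unramified twist of which is isomorphic to $\tau^\vee$. Then there is a continuous $\rho:G_{\mathbb Q}\to\mathrm{GL}_{2n}(\overline{\mathbb Q}_r)$, unramified outside $psr\infty$, such that:

- on the inertia group at $p$, the semisimplification of $\rho$ is $\tau\oplus\tau^\vee$;
- on $G_{\mathbb Q_s}$, the semisimplification of $\rho$ is a sum of powers of $\chi_r$.

Indeed, [CC, Théorème B] gives a self-dual regular algebraic cuspidal representation of $\mathrm{GL}_{2n}/\mathbb Q$ which is Steinberg at $s$, lies in the Bernstein component of $\tau\oplus\tau^\vee$ at $p$, and is unramified at the other finite places. Take its Galois representation [HT], [CHT, Proposition 4.3.1].

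**(Loc)** [Mo, Theorem 1.1.1 and Proposition 1.2.1]. An isomorphism between the absolute Galois groups of finite extensions of $\mathbb Q_p$ preserves inertia groups, Frobenius classes, absolute ramification indices and cyclotomic characters. Open subgroups of $G_{\mathbb Q_p}$ have trivial centralizer.

**(WM)** [Wa, Ma]; see [Da, Theorem 1.6 and §5]. Let $\mathcal L\subset\overline{\mathbb Q}_p$ be the $\mathbb Q$-vector space of logarithms of nonzero algebraic numbers. Suppose an $m\times n$ matrix over $\mathcal L$ has rank less than $mn/(m+n)$. Then, after invertible rational row and column operations, it has an $m'\times n'$ block of zeros with $m'/m+n'/n>1$.

We need (WM) in the following form. Part (a) is due to Waldschmidt.

**Lemma 2.1.** *Let $B\ne0$ and $Z\subset\operatorname{Hom}(B,\mathcal L)$ be finite-dimensional $\mathbb Q$-vector spaces. For a subspace $B'\subset B$, let $z(B')=\dim_{\mathbb Q}Z|_{B'}$, and let $w(B')$ be the dimension of the $\overline{\mathbb Q}_p$-span of $Z|_{B'}$. Put $\theta=\min_{B'\ne0}z(B')/\dim B'$.*

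*(a) We have $w(B)\ge\frac{\theta}{1+\theta}\dim B$.*

*(b) If $w(B)\le\frac12\dim B$, then $z(B')\le2w(B')$ for some $B'\neq0$.*

*Proof.* Let $B_1$ attain the minimum. A zero block as in (WM) in the matrix of $Z|_{B_1}$ would give a subspace with a smaller ratio. Therefore
$$w(B_1)\ge\frac{\theta}{1+\theta}\dim B_1=\frac{z(B_1)}{1+\theta}.$$
The elements of $Z$ vanishing on $B_1$ form a subspace of $\operatorname{Hom}(B/B_1,\mathcal L)$. Its ratios are $(z(B')-z(B_1))/(\dim B'-\dim B_1)\ge\theta$, and its span has dimension at most $w(B)-w(B_1)$. So (a) follows by induction. In (b), part (a) gives $\theta\le1$, and we take $B'=B_1$. ∎

**Lemma 2.2.** *Let $k/\mathbb Q_p$ be finite Galois with group $\Delta$. Let $A\subset k^\times$ be a $\Delta$-stable group of algebraic numbers such that $A\otimes\mathbb Q$ contains $\mathbb Q[\Delta]^m$ for every $m$. Then $\log(A\cap\mathcal O_k^\times)$ spans $k$ over $\mathbb Q_p$. If also $A\not\subset\mathcal O_k^\times$, then $k(A^{1/p^\infty})$ contains $(k^\times)^{1/p^\infty}$.*

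*Proof.* Put $d=|\Delta|$. Choose a submodule $M\cong\mathbb Q[\Delta]^{d^2}$ of $(A\cap\mathcal O_k^\times)\otimes\mathbb Q$. The logarithm is injective on $M$. Apply Lemma 2.1(a) to $B=\mathbb Q[\Delta]$ and the maps $a\mapsto\log(ax)$, for $x\in M$. Since $\dim aM\ge d^2$ for $a\ne0$, we have $\theta\ge d$, and so $w(B)>d-1$. Thus the vectors $(\delta\log x)_{\delta\in\Delta}$ span $k\otimes_{\mathbb Q_p}\overline{\mathbb Q}_p$, which proves the first assertion.

If $A\not\subset\mathcal O_k^\times$, it follows that $A$ topologically generates an open subgroup of the pro-$p$ completion of $k^\times$, say of index $p^e$. Then $y^{p^e}\in A\cdot(k^\times)^{p^{n+e}}$ for all $y\in k^\times$ and all $n$. This gives the second assertion. ∎

**Lemma 2.3.** *Let $R\subset\overline{\mathbb Q}$ be a field containing $r^{1/r^\infty}$ for some prime $r$.*

*(a) An element of $G_{\mathbb Q}$ that fixes $\mathcal O_R^\times\otimes\mathbb Q$ pointwise fixes $R$ pointwise.*

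*(b) Suppose $R/\mathbb Q$ is Galois, and embed $R$ in $\overline{\mathbb Q}_p$ with $p\neq r$. If $k\subset R_p$ is finite Galois over $\mathbb Q_p$ with group $\Delta$, then $(\mathcal O_R^\times\cap k)\otimes\mathbb Q$ contains $\mathbb Q[\Delta]^m$ for every $m$.*

*Proof.* (a) Let $L\subset R$ be a number field containing an $r^2$-th root of $r$. It has a subfield with both real and complex places, so it is not CM. The pointwise stabilizer of $\mathcal O_L^\times\otimes\mathbb Q$ is $G_{L'}$ for a subfield $L'\subset L$ with the same unit rank. Dirichlet's theorem forces $L'=L$.

(b) The extension $(R\cap k)/(R\cap\mathbb Q_p)$ has group $\Delta$. It descends to a $\Delta$-extension $F'/F$ for every sufficiently large number field $F\subset R\cap\mathbb Q_p$. By Hensel's lemma, $R\cap\mathbb Q_p$ contains an $r^n$-th root of $r^{p-1}$ for every $n$. These roots have unbounded degree and at most two real conjugates. So we may assume that $F$ has more than $m$ complex places. Then $\mathcal O_{F'}^\times\otimes\mathbb Q$ contains $\mathbb Q[\Delta]^m$, by the equivariant unit theorem. ∎

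## 3. The local correspondence

Let $(K,S)$ be a pair for which $p$ and another prime $\ell$ are invertible in $\mathcal O_{K,S}$. Write $\Omega$, $G$, $X$ for the associated field, group and set of places. The first assertion of the next lemma is from [Iv1].

**Lemma 3.1.** *Let $v\in X$ with $v\nmid p$. The kernel of $G_{K_v}\to D_v$ has order prime to $p$. Thus a Sylow $p$-subgroup of $D_v$ has the form $H=J\rtimes\mathbb Z_p$, where $J\cong\mathbb Z_p$ is its inertia subgroup and the action on $J$ is faithful. No nontrivial element of $J$ fixes a place of $X$ other than $v$.*

*Proof.* The field $\Omega_v$ contains $\mu_{p^\infty}$ and the $p$-power roots of an $S$-unit of positive valuation. This proves the first two assertions.

Suppose $1\ne g\in J$ fixes $w\ne v$. Choose a finite subextension $L$ separating $v$ and $w$, and an element $\pi\in L$ whose divisor is a positive multiple of $v|_L$. We claim that, after enlarging $L$, some $x\in\mathcal O_{L,S}^\times\otimes\mathbb Z_p$ has nonzero valuation at $v$ and is trivial in the pro-$p$ completion of $L_w^\times$.

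If $w\nmid p$, take a power of $\pi$. If $w\mid p$, apply (CC1) and Lemmas 2.2 and 2.3(b) to $\mathbb Q^{(p\ell)}$. They show that $\log_w\pi$ is a $\mathbb Q_p$-linear combination of logarithms of global units. So we can correct a power of $\pi$ by an element of $\mathcal O_L^\times\otimes\mathbb Z_p$.

The Kummer class of $x$ vanishes on $D_w\cap\operatorname{Gal}(\Omega/L)$. On $J\cap\operatorname{Gal}(\Omega/L)$ it is an injective homomorphism. A nontrivial power of $g$ lies in both groups, which is a contradiction. ∎

Now assume $\mu_{2p}\subset K$. Then $K$ is totally imaginary, and $\chi_p$ takes values in the torsion-free group $1+2p\mathbb Z_p$. For an open subgroup $U$ with fixed field $L$, Poitou–Tate duality [NSW, 8.6.10] gives an exact sequence
$$0\to\mu_{p^n}(L)\to\prod_{v\in S(L)}\mu_{p^n}(L_v)\xrightarrow{\ \phi\ }H^2(U,\mathbb Z/p^n)^\vee\to H^1(U,\mu_{p^n}).\tag{1}$$
The map $\phi$ is a continuous map of compact groups. Its cokernel is a first Tate–Shafarevich group, hence finite.

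Let $C$ be the $G$-module of maps $X\to\mu_{p^\infty}$ that have finite image and are constant on the orbits of some open subgroup. We write it additively. Pass to the limit over $U$ in (1), using restriction and the dual of corestriction. The last term dies, and we obtain
$$I:=\varinjlim_{U,n}H^2(U,\mathbb Z/p^n)^\vee=C/\mu_{p^\infty},\qquad \bar I:=\varinjlim_UH^2(U,\mathbb Z/p)^\vee=C[p]/\mu_p .$$
These $G$-modules depend only on the profinite group $G$ and on $p$.

**Lemma 3.2.** *Let $g\in G$ and $a\in1+2p\mathbb Z_p$. If $a\neq\chi_p(g)$, then $g-a$ is surjective on $I$. If $g$ fixes two places of $X$, then $g-\chi_p(g)$ is not surjective on $I$.*

*Proof.* Let $U$ be open and normal of index $m$. The elements of $C$ constant on $U$-orbits form a divisible group. On it $g^m-a^m$ acts as the nonzero scalar $\chi_p(g)^m-a^m$. So $g-a$ is surjective on this group, and hence on $I$.

If $g$ fixes $v\ne w$, then $f\mapsto f(v)-f(w)$ is a surjection $I\to\mu_{p^\infty}$ that kills $(g-\chi_p(g))I$. ∎

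**Proposition 3.3.** *Assume the hypotheses of Theorem B. Let $p$ be invertible on both sides, and suppose $\mu_{2p}\subset K_1\cap K_2$. Let $v\in X_1$ with $v\nmid p$, and let $H$ be a Sylow $p$-subgroup of $D_v$. Then $\sigma H$ fixes a place $x\in X_2$ with $x\nmid p$, and no open subgroup of $\sigma H$ fixes any other place of $X_2$.*

*Proof.* Identify $G_1$ and $G_2$ through $\sigma$. We first prove:

$(*)$ There is an $x\in X_2$ such that $H\cap D_x$ is open in a Sylow $p$-subgroup of $D_x$.

*Case 1: some $1\ne g\in H$ fixes a second place of $X_1$.* By Lemma 3.2, the two $p$-adic cyclotomic characters agree on $g$. Both kill $J$, because $[H,H]$ is open in $J$. By Lemma 3.1, $g\notin J$, so $g$ generates an open subgroup of $H/J$. Hence the two characters agree on $H$.

We now follow Neukirch's argument, as in [Iv1]. We have $H^2(H,\mu_{p^\infty})=\mathbb Q_p/\mathbb Z_p$, also for the action coming from $\Omega_2$. A nonzero class comes from an open subgroup $U_0\supset H$. For every open $U$ between $H$ and $U_0$, with fixed field $L\subset\Omega_2$, the group $H^2(U,\mu_{p^\infty})$ injects into $\bigoplus_{x\in S_2(L)}\operatorname{Br}(L_x)$. So the supports of our class form an inverse system of nonempty finite sets.

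Choose $x\in X_2$ above a point of its limit. Restriction multiplies local invariants by local degrees. Hence the $p$-part of $(D_x:H\cap D_x)$ is finite, which is $(*)$.

*Case 2: $H$ acts freely on $X_1\smallsetminus\{v\}$.* Write $C_i$ for the module $C[p]$ on side $i$. We have exact sequences
$$0\to\mathbb Z/p\to C_i\xrightarrow{\pi_i}\bar I\to0.$$
We claim that $H^1(H,C_2)\to H^1(H,\bar I)$ is surjective.

As an $H$-module, $\bar I$ is identified by $\pi_1$ with the functions in $C_1$ vanishing at $v$. Let $z$ be a cocycle with values in these functions. Its finitely many values are fixed by an open normal subgroup $U$.

Let $Q\subset C_2^U$ consist of the functions vanishing above one chosen prime of $S_2$. Then $Q$ is $H$-stable and $\pi_2$ is injective on $Q$. By (1), the image of $Q$ in $H^2(U,\mathbb Z/p)^\vee$ is closed of finite index, hence open. By continuity of $\phi$ on side 1, there is a finite set $T\subset S_1$ such that every function in $C_1^U$ vanishing above $T$ maps into $\pi_2(Q)$. (If $S_1$ is finite, take $T=S_1$.)

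Write $z=z'+z''$, where the cocycle $z'$ is supported above $T$ and $z''$ vanishes above $T$. Then $\pi_1z''$ lifts to a cocycle in $Q$. The values of $z'$ are supported on the set of places above $T$ outside $Uv$. This is a profinite set on which $H$ acts freely, so its module of locally constant functions is induced. Hence $z'$ is a coboundary, and the claim follows.

Consequently $H^2(H,\mathbb Z/p)\to H^2(H,C_2)$ is injective. Suppose that $H$ fixes no place of $X_2$. Choose an open normal $U_0$ with $HU_0/U_0$ noncyclic. For open normal $U\subset U_0$, the fixed points of $H$ on $U\backslash X_2$ lie above the finitely many primes ramified in $\Omega_2^{U_0}/K_2$. These finite sets have empty inverse limit, so one of them is empty.

For that $U$, the map $\mathbb Z/p\to C_2^U$ factors through $\bigoplus_{H'}\operatorname{Map}(H/H',\mathbb Z/p)$, where $H'$ runs over the proper subgroups of $H$ containing $H\cap U$. By local class field theory, restriction to each $H'$ kills $H^2(H,\mathbb Z/p)\cong\mathbb Z/p$. This contradicts the injectivity above.

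So $H\subset D_x$ for some $x$. By (CC1) and Lemma 3.1, the Sylow $p$-subgroups of $D_x$ are those of a local absolute Galois group. Their closed subgroups of infinite index have cohomological dimension at most $1$ [NSW, 7.1.8]. Since $H^2(H,\mathbb Z/p)\ne0$, we obtain $(*)$.

*Conclusion.* Closed subgroups of $H$ are generated by two elements. If $x\mid p$, open subgroups of a Sylow $p$-subgroup of $D_x$ are not finitely generated, by (CC1) and Kummer theory. So $x\nmid p$. Then $H\cap D_x$ has dimension $2$ and is open in $H$.

Its commutator subgroup is therefore open in $J$, and so is normal in $H$. It also lies in the inertia group of $x$. By Lemma 3.1, each of its nontrivial elements fixes only the place $x$. Both assertions follow. ∎

*Proof of Theorem B, apart from cyclotomic characters.* By Lemma 3.1, an open subgroup of $D_v$ fixes no place of $X_i$ other than $v$. So any matching of places that matches open subgroups of their decomposition groups is unique and $\sigma$-equivariant. It therefore matches the full decomposition groups. In constructing such a matching we may pass to corresponding open subgroups.

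Let $p$ be invertible on both sides, and arrange that $\mu_{2p}\subset K_i$. Take $v,H,x$ as in Proposition 3.3. Let $d\in D_v$, and let $U\subset G_1$ be open and normal. The groups $H\cap U$ and $d(H\cap U)d^{-1}$ are Sylow subgroups of $D_v\cap U$, so they are conjugate by some $u\in U$. The uniqueness in Proposition 3.3 gives $\sigma(d)x=\sigma(u)x$. As $U$ is arbitrary, $\sigma(d)x=x$. Thus $\sigma D_v\subset D_x$. By symmetry we obtain the required bijection between the places not above $p$.

Return to the original fields, and let $\ell\ne p$ be invertible on side 1. For $v\mid\ell$, the $\mathbb Z_\ell$-rank of $D_v^{\rm ab}$ is $[K_{1,v}:\mathbb Q_\ell]+1$, by (CC1). For $x=\sigma_*v$, the group $D_x$ is a quotient of $G_{K_{2,x}}$. Hence $x\mid\ell$ and $[K_{2,x}:\mathbb Q_\ell]\ge[K_{1,v}:\mathbb Q_\ell]$. Summing,
$$[K_1:\mathbb Q]\le\sum_{x\in S_2,\ x\mid\ell}[K_{2,x}:\mathbb Q_\ell]\le[K_2:\mathbb Q].$$
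By symmetry the two degrees are equal, so $\ell$ is invertible on side 2. Thus the same primes are invertible on both sides. Repeating the construction with $\ell$ in place of $p$ matches the remaining places. ∎

## 4. Transport of units and logarithms

Keep the hypotheses of Theorem B, and let $q$ be invertible on both sides. The proof above shows that $\sigma_*$ matches the places above $q$. By (CC1) and Lemma 3.1, the cohomology of any $D_v$, $v\in X_i$, with coefficients in $\mu_{q^n}$ is that of the local field. The same holds for open subgroups.

For $v\mid q$, (Loc) gives a unique isomorphism $\eta_v:\mu_{q^\infty}(\Omega_1)\to\mu_{q^\infty}(\Omega_2)$ such that $(\sigma,\eta_v)$ preserves the invariant maps on $H^2$ of the open subgroups of $D_v$.

**Lemma 4.1.** *The map $\eta=\eta_v$ is independent of $v\mid q$ and is $\sigma$-equivariant.*

*Proof.* Let $v\ne v'$, and write $\eta_v=t\eta_{v'}$ with $t\in\mathbb Z_q^\times$. Choose corresponding totally imaginary fields $L_i\supset\mu_{q^n}$ such that $L_1$ separates $v$ and $v'$. There is a class in $H^2(\operatorname{Gal}(\Omega_1/L_1),\mu_{q^n})$ with invariant $q^{-n}$ at $v$, invariant $-q^{-n}$ at $v'$, and invariant $0$ elsewhere. Its transport by $(\sigma,\eta_v)$ has invariants $q^{-n}$, $-tq^{-n}$, and $0$ elsewhere.

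Reciprocity gives $t\equiv1\pmod{q^n}$ for all $n$, so $t=1$. Finally, uniqueness gives $\eta_{gv}=\sigma(g)\eta_vg^{-1}$, so $\eta$ is equivariant. ∎

This completes the proof of Theorem B.

By Kummer theory, $H^1(\operatorname{Gal}(\Omega_i/L_i),\mathbb Z_q(1))=\varprojlim\mathcal O_{L_i,S_i}^\times/q^n$. Inside this group, $E_q(L_i)\otimes\mathbb Z_q$ consists of the classes that are torsion locally at every prime of $S_i(L_i)$ not above $q$. So $(\sigma,\eta)$ induces isomorphisms
$$\alpha_q:E_q(L_1)\otimes\mathbb Z_q\xrightarrow{\sim}E_q(L_2)\otimes\mathbb Z_q$$
for corresponding fields. They are $\sigma$-equivariant and compatible with inclusions. By construction, $L_1(\mu_{q^n},x^{1/q^n})$ corresponds to $L_2(\mu_{q^n},\alpha_q(x)^{1/q^n})$.

Through local reciprocity, $\sigma$ also induces an isomorphism of pro-$q$ completions
$$\beta_q:\prod_{v\mid q}\widehat{L_{1,v}^\times}\xrightarrow{\sim}\prod_{v\mid q}\widehat{L_{2,v}^\times}.$$
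Since $\eta$ preserves invariants, local duality shows that $\beta_q$ and $\alpha_q$ are compatible with localization. By (Loc),
$$\operatorname{ord}_{\sigma_*v}\circ\,\alpha_q=\operatorname{ord}_v\qquad(v\mid q).\tag{2}$$

From now on we assume the hypothesis of Theorem A. Thus $\mathbb Q^{(N)}\subset\Omega_1\cap\Omega_2$.

For each $p\mid N$, fix an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$, so that $G_{\mathbb Q_p}\subset G_{\mathbb Q}$. For a number field $L$, put
$$P(L)=\mathbb Q[\operatorname{Hom}(L,\overline{\mathbb Q})].$$
This is a $G_{\mathbb Q}$-module with a commuting action of $\operatorname{Aut}(L)$. For $a=\sum a_\tau\tau\in P(L)$ and $x\in L^\times\otimes\mathbb Q$, put
$$\langle a,x\rangle=\sum a_\tau\,\tau(x)\in\overline{\mathbb Q}^\times\otimes\mathbb Q,\qquad\lambda_a(x)=\log\langle a,x\rangle\in\mathcal L .$$
The map $\lambda_a$ extends to a continuous homomorphism $\prod_{v\mid p}\widehat{L_v^\times}\to\overline{\mathbb Q}_p$. It determines $a$, by the linear independence of embeddings.

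**Definition.** A Galois extension $k/\mathbb Q_p$, possibly infinite, is *good* if, for all corresponding fields $L_1,L_2$ and every $a\in P(L_1)^{G_k}$, there is an element $j(a)\in P(L_2)$ with
$$\lambda_{j(a)}\circ\beta_p=\lambda_a .$$

The point is that $j(a)$ has rational coefficients. By uniqueness, $j$ is linear and equivariant for $\operatorname{Aut}(L_1/K_1)\cong\operatorname{Aut}(L_2/K_2)$.

**The field $\mathbb Q_p$ is good.** Indeed, for $k=\mathbb Q_p$ the relevant maps $\lambda_a$ are spanned by the maps $\log N_{L_{1,v}/\mathbb Q_p}$. Under reciprocity these are, up to a fixed sign, the restrictions of $\log\chi_p$, which $\sigma$ preserves.

Call a Galois extension $R/\mathbb Q$ inside $\mathbb Q^{(N)}$ *$p$-rigid* if there is a $\gamma\in\operatorname{Gal}(R/\mathbb Q)$ with
$$\sigma(g)|_R=\gamma\, g|_R\,\gamma^{-1}\quad(g\in G_1),\qquad(\sigma_*v)|_R=\gamma(v|_R)\quad(v\mid p).$$

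**Lemma 4.2.** *Let $R$ be $p$-rigid. Let $k/\mathbb Q_p$ be Galois, with $\mu_{p^\infty}\subset k$ and $(k^\times)^{1/p^\infty}\subset R_p$. Then $k$ is good.*

*Proof.* It suffices to treat the sum $a$ of a $G_k$-orbit of embeddings of $L_1$. These embeddings induce a single place, which we extend to $v\in X_1$. View $k$ inside $R_v\subset\Omega_{1,v}$, and put $k'=k\cap L_{1,v}$. The orbit consists of all extensions to $L_{1,v}$ of one $\mathbb Q_p$-embedding $\tau$ of $k'$. Hence $\lambda_a=\tau\log N_{L_{1,v}/k'}$.

Under reciprocity, $\lambda_a$ is the restriction to $G_{L_{1,v}}$ of the additive character $\psi$ of $G_{k'}$ attached to $\tau\circ\log$. By Kummer theory, $R_v$ contains every abelian pro-$p$ extension of $k$. So $\psi$ factors through $\operatorname{Gal}(R_v/k')$.

Put $v'=\sigma_*v$. The map $\gamma$ extends to a field isomorphism $R_v\to R_{v'}$ intertwining $g$ and $\sigma(g)$ for $g\in D_v$. Thus $\gamma k'\subset L_{2,v'}$, and
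$$\lambda_a\circ\beta_p^{-1}=\tau\gamma^{-1}\log N_{L_{2,v'}/\gamma k'}.$$
This has the required form. ∎

## 5. The transcendence step

Let $c\in G_{\mathbb Q}$ be a complex conjugation.

**Proposition 5.1.** *Let $k/\mathbb Q_p$ be good, and let $L_1,L_2$ correspond. Let $V\subset P(L_1)$ be an irreducible $\mathbb Q[G_{\mathbb Q}]$-submodule with*
$$V^{G_{\mathbb Q_p}}\ne0,\qquad\dim V^{G_k}\ge2\dim V^c .$$
*Then $V$ occurs in the $G_{\mathbb Q}$-submodule of $P(L_2)$ generated by $j(V^{G_k})$.*

*Proof.* Suppose not. The inequality shows that $V$ is nontrivial. Put $B=V^{G_k}\ne0$. Define maps $z_i:E_p(L_i)\otimes\mathbb Q\to\operatorname{Hom}(B,\mathcal L)$ by
$$z_1(x)(a)=\lambda_a(x),\qquad z_2(y)(a)=\lambda_{j(a)}(y).$$
Their $\mathbb Q_p$-linear extensions satisfy $z_2\circ\alpha_p=z_1$.

Put $Z_i=z_i(\mathcal O_{L_i}^\times\otimes\mathbb Q)$. By (2), $\alpha_p$ identifies the spaces $\mathcal O_{L_i}^\times\otimes\mathbb Q_p$. So $Z_1$ and $Z_2$ have the same $\overline{\mathbb Q}_p$-span $W$.

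The vector $z_1(x)$ depends only on the $G_{\mathbb Q}$-homomorphism $\langle\cdot,x\rangle|_V$. Since $V$ is nontrivial and irreducible, the equivariant unit theorem gives
$$\dim W\le\dim\operatorname{Hom}_{G_{\mathbb Q}}(V,\overline{\mathbb Z}^\times\otimes\mathbb Q)=\dim V^c\le\tfrac12\dim B.\tag{3}$$

We now construct one more vector of logarithms in $W$. Take $0\ne a_0\in V^{G_{\mathbb Q_p}}$. All embeddings inducing a given place $v\mid p$ have the same coefficient $a_v$ in $a_0$, and
$$\operatorname{ord}_p\langle a_0,x\rangle=\sum_{v\mid p}a_v[L_{1,v}:\mathbb Q_p]\operatorname{ord}_v(x).$$
So there is an $x_0\in E_p(L_1)$ for which $\langle a_0,x_0\rangle$ has nonzero valuation. Choose $y_0\in E_p(L_2)\otimes\mathbb Q$ with $\operatorname{ord}_{\sigma_*v}y_0=\operatorname{ord}_vx_0$ for all $v\mid p$. By (2), $\alpha_p(x_0)-y_0\in\mathcal O_{L_2}^\times\otimes\mathbb Q_p$. Hence
$$z_0:=z_1(x_0)-z_2(y_0)\in W\cap\operatorname{Hom}(B,\mathcal L).$$
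Put $Z=Z_1+Z_2+\mathbb Qz_0$. Its span is $W$.

Let $0\ne B'\subset B$. Suppose that $z_1(x)+z_2(y)+tz_0$ vanishes on $B'$, where $x\in\mathcal O_{L_1}^\times\otimes\mathbb Q$, $y\in\mathcal O_{L_2}^\times\otimes\mathbb Q$ and $t\in\mathbb Q$. The kernel of $\log$ on $\overline{\mathbb Q}^\times\otimes\mathbb Q$ is the line spanned by $p$. So for $a\in B'$, the element
$$\langle a,x+tx_0\rangle+\langle j(a),y-ty_0\rangle$$
lies on that line.

The first term lies in the $V$-isotypic component of $\overline{\mathbb Q}^\times\otimes\mathbb Q$. By our supposition the second term has no $V$-component, and neither does $p$. Hence $\langle\cdot,x+tx_0\rangle$ vanishes on $B'$. By irreducibility it vanishes on $V$. Evaluating at $a_0$ and taking valuations gives $t=0$. Then $z_1(x)=0$ and $z_2(y)|_{B'}=0$.

In the notation of Lemma 2.1, we have shown that
$$z(B')=\dim Z_1|_{B'}+\dim Z_2|_{B'}+1\ge2w(B')+1$$
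for every $B'\ne0$. Together with (3), this contradicts Lemma 2.1(b). ∎

## 6. From a good local field to a global isomorphism

Let $\mathcal C$ be the largest subfield of $\mathbb Q^{(N)}$ on which all complex conjugations agree. It is Galois over $\mathbb Q$, and $c$ is central in its Galois group. For $q\mid N$, put
$$A_q=\{x\in E_q(\mathcal C):x\cdot c(x)=1\}.$$
These are the elements of $E_q(\mathbb Q^{(N)})$ of absolute value $1$ in every complex embedding. So $A_q$ contains $\mu_{N^\infty}$ and is closed under taking $r$-th roots for $r\mid N$.

**Proposition 6.1.** *Let $p\ne\ell$ be primes dividing $N$, and let $R\subset\Omega_1$ be a field. Consider either of the following situations.*

*(a) There is a good $k/\mathbb Q_p$ containing $\mu_{\ell^\infty}$ and the image of every embedding $R\to\overline{\mathbb Q}_p$. Put $A=E_\ell(R)$.*

*(b) The primes $p$ and $\ell$ are CM-split, and $R=\mathcal C$. Put $A=A_\ell$.*

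*Then there is a $\gamma\in G_{\mathbb Q}$ such that $\alpha_\ell(x)=\gamma(x)$ in $\overline{\mathbb Q}^\times\otimes\mathbb Q_\ell$ for all $x\in A$.*

*Suppose moreover that $R\subset\mathbb Q^{(N)}$ is Galois over $\mathbb Q$. Let $\Theta$ be the kernel of the action of $\operatorname{Gal}(R/\mathbb Q)$ on $A\otimes\mathbb Q$. Then $R^\Theta$ is $\ell$-rigid.*

*Proof.* Let $F\subset R$ be a number field. In (b), take $k=\mathbb Q_p$, and take $F$ Galois and so large that $c$ moves all its places above $p$ and $\ell$. Call $x\in A\cap F$ *suitable* if it has infinite order, is congruent to $1$ modulo every prime above $p$, and, in case (a), satisfies $N_{F/\mathbb Q}(x)\ne\pm1$.

Let $M_1=K_1F$, and let $M_2$ be the corresponding field. Fix a finite Galois extension $T/\mathbb Q$ containing $M_1M_2(\mu_{2\ell})$.

*Step 1. For suitable $x$, we have $\alpha_\ell(x)=t\gamma(x)$ for some $t\in\mathbb Z_\ell^\times$ and $\gamma\in\operatorname{Gal}(T/\mathbb Q)$.*

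Put $y=\alpha_\ell(x)$. Fix a large $n$, and let $F',M_i',T'$ be obtained from $F,M_i,T$ by adjoining $\mu_{\ell^n}$. For $u\in E_\ell(T)\otimes\mathbb Z_\ell$, let $\kappa_u:G_{T'}\to\mu_{\ell^n}$ be the Kummer character. Since $\mu_{2\ell}\subset T$, we have $H^1(\operatorname{Gal}(T'/T),\mu_{\ell^n})=0$. So $\kappa_u$ is trivial only if $u$ is divisible by $\ell^n$. Also
$$\kappa_u(\gamma^{-1}g\gamma)=\kappa_{\gamma u}(g)^{\chi_\ell(\gamma)^{-1}}\qquad(\gamma\in G_{\mathbb Q}).\tag{4}$$

Put
$$F''=F'(x^{1/\ell^n}),\qquad L_1=M_1'(x^{1/\ell^n}),\qquad L_2=M_2'(y^{1/\ell^n}).$$
The fields $L_1$ and $L_2$ correspond. For large $n$, the cyclic $\ell$-group $\operatorname{Gal}(L_1/M_1')\cong\operatorname{Gal}(L_2/M_2')$ is nontrivial. Let $\Delta$ be its subgroup of order $\ell$. It acts faithfully on $F''$. For a $\Delta$-module $P$, let $P^{\rm new}$ be the kernel of $\sum_{\delta\in\Delta}\delta$.

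After extending scalars to $\overline{\mathbb Q}$, the module $P(L_i)^{\rm new}$ is induced from the sum of the faithful characters of $\operatorname{Gal}(L_i/M_i')$. By (4), $G_{T'}$ acts on it through characters $\kappa_{\gamma x}^t$ if $i=1$, and $\kappa_{\gamma y}^t$ if $i=2$, with $t\in\mathbb Z_\ell^\times$.

Embed $P(F'')$ in $P(L_1)$ by sending each embedding to the sum of its extensions. We shall find $V\subset P(F'')^{\rm new}$ satisfying the hypotheses of Proposition 5.1.

The element $x$ is an $\ell^n$-th power in every completion of $F$ above $p$. So the places above $p$ split completely in $F''/F'$, and $\Delta$ acts freely on the places of $F''$ above $p$. The space $P(F'')^{G_{\mathbb Q_p}}$ is the permutation module on these places.

In case (b), $F''\subset\mathcal C$, and the group $\Delta\times\langle c\rangle$ acts freely on these places. So we can choose an irreducible $V\subset P(F'')^{\rm new}$ with $V^{G_{\mathbb Q_p}}\ne0$ on which $c=-1$. It satisfies the hypotheses.

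In case (a), choose any irreducible $V\subset P(F'')^{\rm new}$ with $V^{G_{\mathbb Q_p}}\ne0$. Every embedding of $F''$ into $\overline{\mathbb Q}_p$ lands in $k$, so $V^{G_k}=V$. By (4), $c$ fixes the character $\kappa_{\gamma x}^t$ only if the product $\gamma(x)\cdot c\gamma(x)$ is an $\ell^n$-th power in $T$. This is impossible for large $n$, since the norm of that product has $\ell$-adic valuation $2\operatorname{ord}_\ell N_{T/\mathbb Q}(x)\neq0$. So $c$ permutes the $G_{T'}$-eigenspaces of $V\otimes\overline{\mathbb Q}$ without fixing any. Its trace is zero, and $\dim V=2\dim V^c$, as required.

The map $j$ is $\Delta$-equivariant, so Proposition 5.1 shows that $V$ occurs in $P(L_2)^{\rm new}$. Comparing characters of $G_{T'}$ gives $\kappa_y=\kappa_{\gamma_nx}^{t_n}$ for some $\gamma_n\in\operatorname{Gal}(T/\mathbb Q)$ and $t_n\in\mathbb Z_\ell^\times$. Hence $y\equiv t_n\gamma_n(x)$ modulo $\ell^n$ in $E_\ell(T)\otimes\mathbb Z_\ell$. A limit point of the pairs $(\gamma_n,t_n)$ proves Step 1.

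*Step 2. One pair $(\gamma,t)$ works for all $x\in A$.*

For each $\gamma\in\operatorname{Gal}(T/\mathbb Q)$, only finitely many of the eigenspaces
$$\{x\in(A\cap F)\otimes\mathbb Q_\ell:\gamma^{-1}\alpha_\ell(x)=tx\},\qquad t\in\mathbb Z_\ell^\times,$$
are nonzero. By Step 1, these finitely many subspaces cover the suitable elements. The suitable elements are Zariski dense, since they form a subgroup of finite index with a proper subspace removed. So one of the subspaces is the whole space. Now let $F$ grow, and use the compactness of $G_{\mathbb Q}\times\mathbb Z_\ell^\times$.

*Step 3. Valuations.*

In (a), applying (2) to $x=\ell$ gives $t=1$. If $R/\mathbb Q$ is Galois, (2) then gives $(\sigma_*v)|_R=\gamma(v|_R)$ for $v\mid\ell$, because valuations of $\ell$-units distinguish the places above $\ell$.

In (b), put $w=v|_{\mathcal C}$ and $w'=\gamma^{-1}((\sigma_*v)|_{\mathcal C})$. By (2), $t\operatorname{ord}_{w'}=\operatorname{ord}_w$ on $A$. Evaluate at $\pi/c(\pi)$, where $\pi\in F$ has divisor a positive multiple of $w|_F$, and let $F$ grow. Either $t=1$ and $w'=w$, or $t=-1$ and $w'=cw$. In the second case replace $\gamma$ by $\gamma c$. We then have $t=1$, and the places match for all $v\mid \ell$.

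Finally, suppose $R\subset\mathbb Q^{(N)}$ is Galois. For $g\in G_1$, the equivariance of $\alpha_\ell$ gives $\sigma(g)\gamma=\gamma g$ on $A\otimes\mathbb Q$. So this identity holds on $R^\Theta$. ∎

The use of auxiliary abelian extensions to single out one $\gamma$ is in the spirit of Uchida's argument [Uc].

## 7. The first large good field

**Proposition 7.1.** *Let $p\neq\ell$ be CM-split primes dividing $N$. Then $\mathbb Q_\ell(\mu_{N^\infty})$ is good.*

Put $\Gamma=\operatorname{Gal}(\mathcal C/\mathbb Q)$. For $q\in\{p,\ell\}$, let $Y_q$ be the profinite set of places of $\mathcal C$ above $q$. The element $c$ acts freely on $Y_q$. By Kronecker's theorem and the finiteness of class groups, valuations give a $\Gamma$-isomorphism
$$A_q\otimes\mathbb Q\cong\{f:Y_q\to\mathbb Q\ \text{locally constant},\ f\circ c=-f\}.\tag{5}$$
These functions separate points. So an element of $\Gamma$ acts trivially on $A_q\otimes\mathbb Q$ if and only if it acts trivially on $Y_q$.

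Let $w\in Y_\ell$ be the place given by $\mathcal C\subset\overline{\mathbb Q}_\ell$, and let $D\subset\Gamma$ be its decomposition group. The element $c$ preserves no $D$-orbit in $Y_\ell$. Otherwise $c$ would lie in the image of $D$ in the abelian group $\operatorname{Gal}(\mathbb Q(\mu_{N^\infty})/\mathbb Q)$.

**Lemma 7.2.** *There are infinitely many $D$-orbits in $Y_\ell$ whose stabilizers in $D$ act trivially on $\mu_{N^\infty}$.*

*Proof.* Choose $x\in A_p$ of infinite order and congruent to $1$ at all places above $\ell$. These places split completely in $\mathbb Q(x^{1/p^n},\mu_{p^n})/\mathbb Q(x,\mu_{p^n})$, and the degrees of these extensions are unbounded. So the homogeneous space $Y_\ell$ is infinite and has no isolated point.

The $D$-orbits are closed, and $\{w\}$ is one of them. So there are infinitely many orbits. By (5), the group $A_\ell^D\subset\mathbb Q_\ell^\times$ has infinite rank. Choose a free subgroup $A_0$ of rank $3$ in it. Put $F=\mathbb Q(A_0)$, so that $D\subset\operatorname{Gal}(\mathcal C/F)$.

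For each prime $r\mid N$, the pro-$r$ completion of $\mathbb Q_\ell^\times$ has rank at most $2$. So some nonzero $x_r\in A_0\otimes\mathbb Z_r$ has trivial image in it. Its Kummer class is represented by a cocycle
$$\kappa_r:\operatorname{Gal}(\mathcal C/F)\to\mathbb Z_r(1)$$
that vanishes on $D$. This class is not torsion, whereas $H^1(\operatorname{Gal}(F(\mu_{N^\infty})/F),\mathbb Z_r(1))$ is torsion. So $\kappa_r$ restricts to a nonzero homomorphism on $\operatorname{Gal}(\mathcal C/F(\mu_{N^\infty}))$.

The targets are pro-$r$ groups for distinct primes $r$. We can therefore choose $g$ in this last group with $\kappa_r(g)\ne0$ for all $r\mid N$. Put $g_n=g^{\ell^n}$. For $d,d'\in D$,
$$\kappa_r(dg_nd')=\chi_r(d)\,\ell^n\kappa_r(g).$$
Taking $r=\ell$ shows that the places $g_nw$ lie in distinct $D$-orbits. If $d\in D$ fixes $g_nw$, then $dg_n\in g_nD$, and the formula gives $\chi_r(d)=1$ for all $r\mid N$. ∎

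**Lemma 7.3.** *Let $\{q,q'\}=\{p,\ell\}$. Suppose $h\in\Gamma$ acts trivially on $\mu_{N^\infty}$ and on $Y_{q'}$. Then for every $x\in A_q$, the element $h(x)/x$ is a root of unity of order prime to $q$.*

*Proof.* Let $A'\subset A_q$ consist of the elements whose residue at every place of $Y_{q'}$ has order prime to $q$. This group is $\Gamma$-stable and has no $q$-torsion. Since $h$ fixes these places and fixes $\mu_{q^\infty}$, we have $h(u)/u\in A'$ for all $u\in A_q$.

Apply this to a $q^n$-th root $u$ of $x$. It shows that $y=h(x)/x$ has a $q^n$-th root in $A'$. That root is unique, so it lies in $\mathbb Q(y)$. As $n$ is arbitrary, $y$ is a root of unity. Its order is prime to $q$ because $y\in A'$. ∎

*Proof of Proposition 7.1.* Let $\Theta$ be the kernel of the action of $\Gamma$ on $A_\ell\otimes\mathbb Q$. By Proposition 6.1(b), the field $R=\mathcal C^\Theta$ is $\ell$-rigid.

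The group $\Theta$ acts trivially on $Y_\ell$, and hence on $\mu_{N^\infty}$ by Lemma 7.2. Lemma 7.3 with $q=p$ shows that it acts trivially on $A_p\otimes\mathbb Q$, and hence on $Y_p$. Lemma 7.3 with $q=\ell$ then shows that $h(x)/x$ has finite order prime to $\ell$ for all $h\in\Theta$ and $x\in A_\ell$. Consequently
$$\mu_{N^\infty}\subset R,\qquad(A_\ell\cap R)^{1/\ell^\infty}\subset R.\tag{6}$$
Also, every element of $A_\ell$ has a positive power in $R$.

Let $k=\mathbb Q_\ell(\mu_{N^n})$ and $\Delta=\operatorname{Gal}(k/\mathbb Q_\ell)$. Given $m$, choose $m$ orbits as in Lemma 7.2 whose union $Y'$ is disjoint from $cY'$. By (5), $A_\ell\otimes\mathbb Q$ surjects $D$-equivariantly onto the locally constant functions on $Y'$. Taking invariants under $\ker(D\to\Delta)$ gives a surjection
$$(A_\ell\cap R\cap k)\otimes\mathbb Q\to\mathbb Q[\Delta]^m,$$
which splits by semisimplicity. By (5) and taking norms, $A_\ell\cap R\cap k$ also contains an element of nonzero valuation at $w$.

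Lemma 2.2 and (6) now give $(k^\times)^{1/\ell^\infty}\subset R_\ell$. This holds for all $n$. So Lemma 4.2 applies to $\mathbb Q_\ell(\mu_{N^\infty})$. ∎

## 8. Changing the prime, and the proof of Theorem A

For a Galois extension $k/\mathbb Q_p$, let $R(k)$ be the largest subfield of $\mathbb Q^{(N)}$ all of whose embeddings into $\overline{\mathbb Q}_p$ land in $k$. It is Galois over $\mathbb Q$.

**Proposition 8.1.** *Let $p,\ell,r$ be distinct primes dividing $N$. Let $k/\mathbb Q_p$ be good, with $\mu_{N^\infty}\subset k$. Then $R(k)_\ell$ is good, and it contains $\mu_{N^\infty}$ and $\ell^{1/r^\infty}$.*

*Proof.* Put $R=R(k)$. Let $q\in\{\ell,r\}$. Since $\mu_{q^\infty}\subset k$, Hensel's lemma shows that $k$ contains all $q$-power roots of its units. Therefore $R$ contains
$$\mu_{N^\infty},\qquad r^{1/r^\infty},\qquad\ell^{1/r^\infty},\qquad E_\ell(R)^{1/\ell^\infty}.$$
By Proposition 6.1(a) and Lemma 2.3(a), $R$ is $\ell$-rigid.

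Let $k'\subset R_\ell$ be finite Galois over $\mathbb Q_\ell$. By Lemma 2.3(b), Lemma 2.2 applies to the group $E_\ell(R)\cap k'$, which contains $\ell$. Hence $R_\ell$ contains all $\ell$-power roots of all its elements. By Lemma 4.2 it is good. ∎

**Proposition 8.2.** *The field $\overline{\mathbb Q}_p$ is good for some $p\mid N$.*

*Proof.* By Proposition 7.1, the field $k_1=\mathbb Q_p(\mu_{N^\infty})$ is good for some $p\mid N$. Let $s$ and $r$ be two other primes dividing $N$. Applying Proposition 8.1 twice gives good fields
$$k_2=R(k_1)_s\supset\mathbb Q_s(\mu_{N^\infty},s^{1/r^\infty}),\qquad k_3=R(k_2)_p\supset\mathbb Q_p(\mu_{N^\infty}).$$
We show that $k_3=\overline{\mathbb Q}_p$.

Take $\tau$ and $\rho$ as in (CC2). The image under $\rho$ of the absolute Galois group of $\mathbb Q_s(\mu_{r^\infty})$ is compact and unipotent, hence pro-$r$. The maximal pro-$r$ extension of $\mathbb Q_s(\mu_{r^\infty})$ is $\mathbb Q_s(\mu_{r^\infty},s^{1/r^\infty})$, which lies in $k_2$. So the field cut out by $\rho$ lies in $R(k_2)$.

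Let $I_p\subset G_{\mathbb Q_p}$ be the inertia group. It follows that $\tau$ is trivial on $G_{k_3}\cap I_p$.

Any irreducible representation of $G_{\mathbb Q_p}$ with finite image satisfies the hypothesis of (CC2) after a twist by a finite-order character of $\operatorname{Gal}(\mathbb Q_p(\mu_{p^\infty})/\mathbb Q_p)$. Indeed, it suffices to give its determinant order greater than $2$ on inertia. Since $\mu_{p^\infty}\subset k_3$, every such representation is trivial on $G_{k_3}\cap I_p$. Thus $G_{k_3}\cap I_p=1$.

We conclude as in [Ch]. The normal subgroups $G_{k_3}$ and $I_p$ commute. The group $G_{\mathbb Q_p}/I_p$ acts faithfully on tame inertia. So $G_{k_3}\subset I_p$, and $G_{k_3}=1$. ∎

*Proof of Theorem A.* Take $p$ as in Proposition 8.2, and let $\ell\ne p$ be a prime dividing $N$. Apply Proposition 6.1(a) with $k=\overline{\mathbb Q}_p$ and $R=\Omega_1$. We obtain a $\gamma\in G_{\mathbb Q}$ that induces the isomorphism
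$$\alpha_\ell:E_\ell(\Omega_1)\otimes\mathbb Q_\ell\xrightarrow{\sim}E_\ell(\Omega_2)\otimes\mathbb Q_\ell .$$
By Lemma 2.3(a), the pointwise stabilizers of these two spaces in $G_{\mathbb Q}$ are $G_{\Omega_1}$ and $G_{\Omega_2}$. Hence $\gamma\Omega_1=\Omega_2$.

For $g\in G_1$, the automorphisms $\sigma(g)$ and $\gamma g\gamma^{-1}$ agree on $E_\ell(\Omega_2)\otimes\mathbb Q_\ell$, because $\alpha_\ell$ is equivariant. By the same lemma they agree on $\Omega_2$. Taking fixed fields gives $\gamma K_1=K_2$. By Lemma 3.1, $S_i$ is exactly the set of finite primes ramified in $\Omega_i/K_i$. So $\gamma S_1=S_2$.

For uniqueness (also proved in [Sh2]), let $\delta$ be an automorphism of $\Omega_1$ commuting with $G_1$. For $v\mid p$ we have $D_{\delta v}=D_v$, so $\delta v=v$. By (CC1), $\delta$ induces an element of $G_{\mathbb Q_p}$ centralizing an open subgroup. By (Loc), $\delta=1$. ∎
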